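# Tameness and a dimension gap for locally symmetric spaces of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an irreducible symmetric space of noncompact type and rank $r\ge 3$, and let $\Gamma$ be any torsion-free discrete subgroup of $\mathrm{Isom}(X)^\circ$. We prove that $\Gamma\backslash X$ is the interior of a compact manifold with boundary if and only if $\Gamma$ has a finite classifying space. For $r\geq 2$ we also prove that a torsion-free Zariski dense discrete subgroup of infinite covolume has homological dimension at most $\dim X-r$, as conjectured by Connell, McReynolds and Wang.

## 1. Introduction

Throughout, $G$ is a connected simple Lie group with finite centre and real rank $r\ge2$, $X=G/K$ is its symmetric space, and $n=\dim X$. A manifold is *tame* if it is diffeomorphic to the interior of a compact manifold with possibly empty boundary. A group is of *type F* if it has a finite classifying complex.

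**Theorem A.** Let $r\ge3$ and let $\Gamma<G$ be discrete and torsion-free. Then $M=\Gamma\backslash X$ is tame if and only if $\Gamma$ is of type F. If in addition $\Gamma$ is Zariski dense and not a lattice, the compactification $(\overline M,\partial\overline M)$ is an $(r-1)$-connected pair. In particular, $\partial \overline M$ is then connected with fundamental group $\Gamma$.

**Theorem B.** Let $\Gamma<G$ be discrete, torsion-free and not a lattice. Assume that $\Gamma$ is Zariski dense, or that it has no nontrivial unipotent element. Then $\operatorname{hd}\Gamma\le n-r$. If $\Gamma$ is finitely generated, then $\operatorname{cd}\Gamma\le n-r$.

Here hd and cd denote homological and cohomological dimension over $\mathbb Z$.

### Previous results

Quotients by lattices are tame, by Margulis arithmeticity and Borel–Serre [BS]. In infinite volume, Kapovich–Leeb [KL] constructed bordifications of $\Gamma\backslash X$ for all discrete groups, and obtained compactifications for Anosov groups. Guichard–Kassel–Wienhard [GKW] also proved tameness for Anosov groups, and raised the problem of compactifying more general quotients.

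Theorem A makes no assumption on the embedding beyond discreteness. For example, it applies to every discrete faithful representation of a torsion-free hyperbolic group or of a right-angled Artin group. It is a higher rank analogue of Marden's tameness conjecture for hyperbolic 3-manifolds, proved by Agol [A] and Calegari–Gabai [CG]. Finite generation cannot replace type F, since $F_2\times F_2<\mathrm{SL}_4(\mathbb Z)$ has finitely generated subgroups that are not finitely presented.

Theorem B proves Conjectures 1 and 2 of Connell–McReynolds–Wang [CMW], which are immediate in rank one. For classical groups they obtained $\operatorname{hd}\Gamma<n-\alpha r$ with $\alpha\in\{1/8,3/16,1/4\}$. They assumed a positive lower bound on the injectivity radius and a regularity condition on the growth indicator. Frączyk–Lowe [FL] obtained related results for $\mathrm{SL}_{r+1}(\mathbb R)$ in codimension up to about $r/8$. Vanishing below the rank for $L^p$-coefficients was proved in [BBBS], whereas Theorem B concerns arbitrary coefficients.

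The bound in Theorem B is attained by cocompact lattices of $\mathrm{SO}(p,q-1)$ inside $\mathrm{SO}(p,q)$, for $3\le p\le q$. I do not know whether a Zariski dense non-lattice attains it. Tameness in rank two is not settled here.

### Method

Section 2 pushes complexes of dimension less than $r$ from the thick part to infinity along random Weyl chambers. Sections 3 and 4 bound the homological dimension of the thin part in terms of subgroups that are not Zariski dense. Section 5 combines these facts. Section 6 shows that a Zariski dense group with a large non-dense subgroup is a lattice, by reduction to a theorem of Benoist–Miquel.

Several ideas have precedents. Reduction to the thin part appears in [K, CMW], and decay of matrix coefficients is used in [FL]. Coning to an opposite chamber is the mechanism of the Solomon–Tits theorem, and a measurable opposition complex is used in [BBBS]. Proposition 4.2 adapts poset arguments of Quillen [Q] and Bouc. Lemma 4.3 is a variant of an argument of Kazhdan–Margulis and Gelander [Ge]. Building a rational form from unipotent lattices goes back to Margulis; see [BM].

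### Conventions

A torsion-free discrete subgroup embeds in the adjoint group, so we assume $G=\mathbf G(\mathbb R)^\circ\subset \mathrm{GL}(\mathfrak g)$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and $o=eK$. A tilde denotes the preimage in $X$ of a subset of $M=\Gamma\backslash X$.

A group is *neat* if the eigenvalues of each of its elements generate a torsion-free group. Finitely generated linear groups have neat normal subgroups of finite index [R, Ch. VI]. Every subgroup of a neat group has connected Zariski closure. A discrete Zariski dense subgroup of a unipotent group is a cocompact lattice, and its logarithms span a rational form of the Lie algebra [R, Ch. II].

Using the Hilbert–Schmidt norm associated with $K$, put
$$q_\gamma(gK)=\|g^{-1}\gamma g-1\|^2,\qquad m=\min\Big(1,\ \min_{\gamma\in\Gamma\setminus\{1\}}q_\gamma\Big).$$
The family of sets $\{q_\gamma\le1\}$ is locally finite, so $m$ is a positive continuous function on $M$. Let $M_{\ge\varepsilon}=\{m\ge\varepsilon\}$.

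For $gK$ above $M_{\ge\varepsilon}$, the number of elements of $g^{-1}\Gamma g$ in a given compact set is uniformly bounded. Applying this to the powers of an element shows that the injectivity radius is bounded below on $M_{\ge\varepsilon}$.

## 2. Pushing the thick part to infinity

In this section $\Gamma$ is discrete, torsion-free and not a lattice. Then $L^2(\Gamma\backslash G)$ has no nonzero invariant vector. Since $r\ge2$, there are $c,\kappa>0$ such that
$$|\langle e^v\psi,\varphi\rangle|\le c\,e^{-\kappa|v|}\|\psi\|\|\varphi\| \tag{1}$$
for all $K$-invariant $\varphi,\psi\in L^2(\Gamma\backslash G)$ and all $v$ in the closed positive chamber $\mathfrak a^+$. This is due to Cowling and Howe; see [Oh].

For a chamber $\sigma$ of the Tits building $\partial X$, let $V(x,\sigma)$ be the union of the rays from $x$ to $\sigma$. Let $\nu_x$ be the probability measure on chambers invariant under the stabilizer of $x$. Call $\sigma$ *transient* if $V(x,\sigma)\to M$ is proper. This does not depend on $x$.

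For compact $C\subset M$, let $C^j$ be its closed $j$-neighbourhood, and put
$$u_C(x)=\nu_x\{\sigma: V(x,\sigma)\cap\widetilde C\neq\emptyset\}.$$
This function descends to $M$.

**Lemma 2.1.** Almost every chamber is transient. Moreover, $u_C(x)\to0$ as $x\to\infty$ in $M_{\ge\varepsilon}$.

*Proof.* Let $x=go$ lie above $M_{\ge\varepsilon}$. For $v\in\mathfrak a^+$ put
$$E_v=\{k\in K: gke^vo\in\widetilde{C^1}\}.$$
Write $G=KAN$. Choose a compact identity neighbourhood $O\subset AN$ whose elements move every point of $e^{\mathfrak a^+}o$ by at most $1$. For $h\in E_vO$, the point $\Gamma gh$ lies above the closed unit ball about $x$, and $\Gamma ghe^v$ lies above $C^2$.

The Haar measure of $E_vO$ is a fixed multiple of $|E_v|$. The map $h\mapsto\Gamma gh$ has multiplicity on $KO$ bounded in terms of $\varepsilon$. Apply (1) to the indicator functions of the sets above the unit ball and above $C^2$. This gives
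$$|E_v|\le c(C,\varepsilon)\,e^{-\kappa|v|}.$$
Also, $E_v$ is empty if $|v|<\operatorname{dist}(x,\widetilde C)-1$. Summing over a maximal $1$-separated subset of $\mathfrak a^+$ proves the second assertion. The first follows from Borel–Cantelli, applied to an exhaustion by sets $C$. ∎

**Lemma 2.2.** For every $b$ there is $\eta>0$ with the following property. Let $Y$ be a countable simplicial complex of dimension at most $r-1$, in which each simplex is a face of at most $b$ simplices. Let $f:Y\to M$ be a map whose restriction to each simplex lifts to a set of diameter at most $1$ in $X$. For each simplex $\tau$, let $x_\tau\in f(\tau)$, and let $C_\tau\subset M$ be compact, possibly empty, with $u_{C_\tau^1}(x_\tau)<\eta$.

Then $f$ extends to a map $F:Y\times[0,\infty)\to M$ whose restriction to each $\tau\times[0,\infty)$ is proper and misses $C_\tau$.

*Proof.* Pull back the cover $X\to M$ to get $\widetilde f:\widetilde Y\to X$. All choices below are made on one lift of each simplex and extended equivariantly.

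*Random chambers.* Choose independent chambers $\sigma_\tau$ with laws $\nu_{x_\tau}$. Define finite lists $\Sigma_\tau$ of chambers inductively. For a vertex, $\Sigma_\tau$ consists of $\sigma_\tau$. Otherwise, $\sigma_\tau$ is almost surely opposite to every chamber $\sigma'$ listed for a proper face of $\tau$. Let $\Sigma_\tau$ list all chambers in the apartments spanned by the pairs $(\sigma_\tau,\sigma')$.

The length of $\Sigma_\tau$ is bounded in terms of $G$. Each entry is a $G$-equivariant Borel function of the at most $2^r$ variables $\sigma_\rho$, $\rho\subset\tau$. If all these variables had law $\nu_{x_\tau}$, each entry would have that law too, by invariance under the stabilizer of $x_\tau$. The densities $d\nu_y/d\nu_x$ are uniformly bounded for $\operatorname{dist}(x,y)\le1$. Hence the actual law of each entry is at most a constant times $\nu_{x_\tau}$.

Call $\tau$ *bad* if $\Sigma_\tau$ is undefined, contains a non-transient chamber, or contains a chamber $\sigma$ for which $V(x_\tau,\sigma)$ meets $\widetilde{C^1_\tau}$. This has probability at most $c_1\eta$, where $c_1$ depends only on $G$.

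*Avoiding all bad events.* Enumerate the simplices and fix the values $\sigma_\rho$ one at a time. Fixing $\sigma_\rho$ affects at most $b$ bad events. By Markov's inequality, some value multiplies each of their conditional probabilities by at most $b+1$.

Each event is affected at most $2^r$ times, after which its conditional probability is $0$ or $1$. If $(b+1)^{2^r}c_1\eta<1$, we obtain a choice with no bad simplex.

*A map to the building.* We construct $\xi:\widetilde Y\to\partial X$ with $\xi(\tau)\subset\bigcup\Sigma_\tau$. Send a vertex to the centre of its chamber. Suppose that $\xi$ is defined on $\partial\tau$, which has dimension at most $r-2$. Within the chambers listed for the proper faces, homotope $\xi|_{\partial\tau}$ into the $(r-2)$-skeleton of the building.

No point of that skeleton is antipodal to the centre of $\sigma_\tau$. We can therefore contract along the unique Tits geodesics to this centre. Apartments are convex, so the contraction stays in $\bigcup\Sigma_\tau$. This extends $\xi$ over $\tau$.

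Let $F(y,t)$ be the image in $M$ of the point at time $t$ on the ray from $\widetilde f(y)$ to $\xi(y)$. For $y\in\tau$, this ray stays within distance $1$ of the ray from $x_\tau$ to $\xi(y)$. The latter lies in $V(x_\tau,\sigma)$ for some $\sigma\in\Sigma_\tau$. Both conclusions follow. ∎

**Proposition 2.3.** Fix $\varepsilon>0$.

(a) If $Q\subset M_{\ge\varepsilon}$ is a closed subpolyhedron of $M$, then the map of locally finite homology $H_k^{lf}(Q;\mathcal L)\to H_k^{lf}(M;\mathcal L)$ is zero for every $k<r$ and every local system $\mathcal L$ on $M$.

(b) If $r\ge3$, then for every compact $C\subset M$ there is a compact $D\supset C$ such that every loop in $M_{\ge\varepsilon}\setminus D$ that contracts in $M$ contracts in $M\setminus C$.

*Proof.* (a) Choose $\rho<1/10$ smaller than one tenth of the injectivity radius on $Q$. Let $Y'$ be the nerve of the open $\rho$-balls about a maximal $\rho$-separated subset of $Q$. It has bounded degree. Centres of mass define a proper map $f:Y'\to M$. A partition of unity shows that the inclusion of $Q$ factors through $f$ up to proper homotopy. It therefore suffices to treat the $(r-1)$-skeleton $Y$ of $Y'$.

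Take each $x_\tau$ to be the image of a vertex. By Lemma 2.1, we can choose admissible sets $C_\tau$ so that each compact subset of $M$ lies in all but finitely many of them. The map $F$ of Lemma 2.2 is then proper. The locally finite homology of $Y\times[0,\infty)$ vanishes, which proves (a).

(b) Triangulate a null-homotopy $Y=[0,1]^2\to M$ by a fine standard grid, so that $b=13$. Take $C_\tau=C$ on the boundary and $C_\tau=\emptyset$ elsewhere. By Lemma 2.1, this is admissible for a large $D$ independent of the loop. For large $t$, the restriction of $F$ to $(\partial Y\times[0,t])\cup(Y\times\{t\})$ is the required disc. ∎

## 3. A dimension function

For a connected real algebraic group $H$, let $\delta(H)$ be the dimension of the quotient of $H(\mathbb R)$ by a maximal compact subgroup. Equivalently, it is the dimension of a maximal connected split solvable subgroup. Thus $\delta$ is monotone and additive in extensions. A torsion-free discrete subgroup of $H(\mathbb R)$ has cohomological dimension at most $\delta(H)$.

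Let $\Delta<G$ be neat and discrete. Let $H$ be its Zariski closure and $R$ the solvable radical of $H$. Define
$$d(\Delta)=\operatorname{cd}(\Delta\cap R)+\delta(H/R).$$

**Lemma 3.1.** We have $\operatorname{cd}\Delta\le d(\Delta)$. If $\Delta'\le\Delta$, then $d(\Delta')\le d(\Delta)$. The last inequality is strict if $\Delta'$ has a normal nilpotent subgroup not contained in $R$.

*Proof.* By Auslander's theorem [R, Thm. 8.24], the closure of the image of $\Delta$ in $(H/R)(\mathbb R)$ has solvable identity component. Its Lie algebra is an ideal by Zariski density, so the image is discrete.

Let $\pi:H\to\overline H$ be the further quotient by the centre and the compact factors. Then $\pi(\Delta)$ is discrete. If $\pi(\gamma)$ has finite order, so does the image of $\gamma$ in $H/R$, and neatness gives $\gamma\in R$. Thus $\pi(\Delta)\cong\Delta/(\Delta\cap R)$ is torsion-free, and the first assertion follows.

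Let $H'$ be the Zariski closure of $\Delta'$ and $R'$ its radical. Then
$$\operatorname{cd}(\Delta'\cap R')\le\operatorname{cd}(\Delta\cap R)+\delta(\pi R').$$
The kernel of $H'/R'\to\pi H'/\pi R'$ has compact real points. Hence
$$d(\Delta')\le\operatorname{cd}(\Delta\cap R)+\delta(\pi H')\le d(\Delta).$$

Suppose that equality holds. Then $\pi H'$ contains an Iwasawa subgroup $\overline A\,\overline N$ of $\overline H$. Let $\Theta$ be a normal nilpotent subgroup of $\Delta'$. The Zariski closure of $\pi\Theta$ is a product $S\times U$ of a torus and a unipotent group.

The connected group $\pi H'$ normalizes, and so centralizes, $S$. The centralizer of $\overline A\,\overline N$ in $\overline H$ is trivial, so $S=1$. Thus $\pi\Theta$ is a lattice in $U$. Therefore $\pi\Delta'$, and by density $\pi H'$, preserves volume on $U$.

Since $\overline N$ normalizes $U$ and is maximal unipotent, $U\subset\overline N$. But $\overline A$ has an element expanding $\overline N$. So $U=1$ and $\Theta\subset R$. ∎

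In Sections 4 and 5 we assume:

$(*)$ *The group $\Gamma$ is neat, discrete and not a lattice, and $d(\Delta)\le n-r$ for every subgroup $\Delta\le\Gamma$ that is not Zariski dense.*

## 4. The thin part

Fix $0<\varepsilon<1$ so small that the following hold.

- For every $x$, the elements $\gamma$ with $q_\gamma(x)\le\varepsilon$ generate a nilpotent group. This is the Zassenhaus lemma [R, Thm. 8.16].
- An integer matrix of size at most $\dim\mathfrak g$, with all eigenvalues within $\sqrt\varepsilon$ of $1$, is unipotent. This holds for small $\varepsilon$ because the characteristic polynomial is integral.

Put $T=\{m<\varepsilon\}\subset M$. Let $\ell(\gamma)=\sum|\lambda_i-1|^2$, summed over the eigenvalues of $\gamma$. Schur's inequality gives $q_\gamma\ge\ell(\gamma)$, with equality at the points where $\gamma$ is a normal operator.

Call $\gamma\ne1$ *small* if $\ell(\gamma)<\varepsilon$. Nontrivial unipotent elements are small.

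Along any geodesic, $q_\gamma$ is a nonnegative combination of exponentials. So the sets $T_\gamma=\{q_\gamma<\varepsilon\}$, for small $\gamma$, form a locally finite cover of $\widetilde T$ by open convex sets.

**Lemma 4.1.** (a) A solvable subgroup of $\Gamma$ generated by small elements is nilpotent.

(b) Small elements $\gamma_1,\dots,\gamma_k$ generate a nilpotent group if and only if $\bigcap T_{\gamma_i}\ne\emptyset$.

*Proof.* (a) Let $H$ be the Zariski closure, which is connected and solvable. The commutator subgroup of the discrete group is a lattice in the unipotent group $[H,H]$. Each small generator therefore acts on $[\mathfrak h,\mathfrak h]$ by an integer matrix, hence unipotently. By Lie–Kolchin, all of $H$ does. So $H$ is nilpotent.

(b) One implication is the Zassenhaus lemma. For the other, write the Zariski closure as $S\times U$, with $S$ a torus and $U$ unipotent. By Mostow's theorem on reductive subgroups, there is $x\in X$ whose Cartan involution preserves $S$. The elements of $S(\mathbb R)$ are normal operators at $x$.

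The reductive centralizer of $S$ contains a real one-parameter subgroup $a_t$ with $a_t^{-1}ua_t\to1$ for all $u\in U$. Then $q_{\gamma_i}(a_tx)\to\ell(\gamma_i)<\varepsilon$ for every $i$. ∎

**Proposition 4.2.** For every local system $\mathcal L$ on $T$ and every $j>n-r$,
$$H_j(T;\mathcal L)=H^j(T;\mathcal L)=0.$$

*Proof.* For $\Delta\le\Gamma$, let $\mathcal N(\Delta)$ be the poset of Zariski closures of nilpotent groups generated by nonempty sets of small elements of $\Delta$. Its members are connected, so dimension increases strictly along chains. We identify posets with their order complexes. Recall that pointwise comparable poset maps are homotopic [Q].

By Lemma 4.1(b), sending a simplex of the nerve of $\{T_\gamma\}$ to the closure of the group it generates gives a poset map to $\mathcal N(\Gamma)$. The preimage of each lower set $\mathcal N(\Gamma)_{\le\Lambda}$ is a full simplex. By the nerve theorem and Quillen's fibre lemma [Q, Prop. 1.6], there is an equivariant map $\widetilde T\to\mathcal N(\Gamma)$ that is a homotopy equivalence. Thus
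$$T\simeq E\Gamma\times_\Gamma\mathcal N(\Gamma).$$

Say that a $\Delta$-complex, or pair of $\Delta$-complexes, has *size at most $e$* if its Borel construction has no homology or cohomology above degree $e$, for any local coefficients.

**Claim.** If $\Lambda\in\mathcal N(\Delta)$ is normalized by $\Delta$, then $(\mathcal N(\Delta)_{\ge\Lambda},\mathcal N(\Delta)_{>\Lambda})$ has size at most $d(\Delta)$.

We argue by descending induction on $\dim\Lambda$, for all $\Delta$ at once. First we show, allowing also $\Lambda=1$, that the Claim in dimensions greater than $\dim\Lambda$ implies
$$\mathcal N(\Delta)_{>\Lambda}\ \text{ has size at most }\ \max_{\Lambda'>\Lambda}d(N_\Delta(\Lambda')). \tag{2}$$

Build this complex by adding vertices in order of decreasing dimension. Adding $\Lambda'$ attaches the cone $\mathcal N(\Delta)_{\ge\Lambda'}$ along $\mathcal N(\Delta)_{>\Lambda'}$. The stabilizer of this pair is $\Delta'=N_\Delta(\Lambda')$. By excision and the exact sequences of the filtration, it suffices to show that
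$$\mathcal N(\Delta')_{>\Lambda'}\subset\mathcal N(\Delta)_{>\Lambda'}$$
is a homotopy equivalence.

Send $\Lambda''>\Lambda'$ to the closure of the group generated by the small elements of $\Delta'\cap\Lambda''$. This is an order-preserving retraction lying below the identity, provided its values strictly contain $\Lambda'$.

To check this, let $\Theta$ be generated by the small elements of $\Delta\cap\Lambda''$. Let $\Theta_k$ be the last term of its lower central series not contained in $\Lambda'$. Since $[\Theta_k,\Theta]\subset\Lambda'$, the group $\Theta_k$ normalizes $\Theta\cap\Lambda'$, and hence $\Lambda'$. It is generated by small elements, because it either equals $\Theta$ or is unipotent. This proves (2).

Now let $R$ be the radical of the Zariski closure of $\Delta$. There are two cases in the Claim.

*Case 1: some small element of $\Delta\cap R$ lies outside $\Lambda$.* For $\Lambda'\ge\Lambda$, let $\phi(\Lambda')$ be the algebraic group generated by $\Lambda'$ and all small elements of $\Delta\cap R$. It is solvable, so it belongs to $\mathcal N(\Delta)$ by Lemma 4.1(a). The inequalities
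$$\Lambda'\le\phi(\Lambda')\ge\phi(\Lambda)>\Lambda$$
contract $\mathcal N(\Delta)_{>\Lambda}$. Both members of the pair are contractible, so all its relative groups vanish.

*Case 2: all small elements of $\Delta\cap R$ lie in $\Lambda$.* Then $\Delta\cap\Lambda'\not\subset R$ for every $\Lambda'>\Lambda$. By Lemma 3.1 and (2), $\mathcal N(\Delta)_{>\Lambda}$ has size at most $d(\Delta)-1$. The cone has size at most $\operatorname{cd}\Delta\le d(\Delta)$. The exact sequence of the pair proves the Claim.

Finally, apply (2) with $\Delta=\Gamma$ and $\Lambda=1$. Since $G$ is simple, none of the normalizers is Zariski dense. So $(*)$ gives the result. ∎

For $0<s<\varepsilon$, put $\Omega_s=\{s<m<\varepsilon\}$.

**Lemma 4.3.** We have $H^k(T,\Omega_s;\mathcal L)=0$ for $k=0,1$ and every local system $\mathcal L$ on $T$.

*Proof.* For small $\gamma$, let $Z_\gamma=\{q_\gamma=\ell(\gamma)\}$. If it is nonempty, conjugate so that $o\in Z_\gamma$. For $y\in\mathfrak p$, the function $q_\gamma(e^{ty}o)$ is constant if $\gamma y=y$, and strictly convex otherwise. So $Z_\gamma=\exp(\mathfrak p^\gamma)o$ is a proper totally geodesic submanifold. Such submanifolds have codimension at least $r\ge2$ [BO]. Let $Z$ be their union, which is locally finite.

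Fix $x\in\widetilde T\setminus Z$, and conjugate so that $x=o$. The small elements with $q_\gamma(o)\le\varepsilon$ lie in one Borel subgroup of $\mathbf G(\mathbb C)$. The compact form with Lie algebra $\mathfrak k+i\mathfrak p$ meets this Borel subgroup in a maximal torus. Let $y=y_1+iy_2\in\mathfrak p+i\mathfrak k$ be the element of the corresponding complex Cartan subalgebra on which all simple roots equal $1$. Its norm depends only on $G$.

For each of these $\gamma$ there is an orthogonal decomposition
$$\gamma-1=\sum_{j\ge0}A_j,\qquad[\operatorname{ad}y,A_j]=jA_j.$$
The operator $1+A_0$ is the component of $\gamma$ in the complex torus. It is normal and has the same eigenvalues as $\gamma$, so $\|A_0\|^2=\ell(\gamma)$. Since $\gamma$ is real,
$$\frac d{dt}\Big|_{t=0}q_\gamma(e^{-ty_1}o)=2\operatorname{Re}\langle[\operatorname{ad}y,\gamma],\gamma-1\rangle=2\sum_j j\|A_j\|^2\ge2\big(q_\gamma(o)-\ell(\gamma)\big).$$

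A partition of unity now gives a bounded, smooth, $\Gamma$-invariant vector field $V$ on $\widetilde T\setminus Z$ such that
$$Vq_\gamma>q_\gamma-\ell(\gamma)>0$$
whenever $\gamma$ is small and $q_\gamma\le\varepsilon$.

A forward trajectory enters no new set $T_\gamma$. For the finitely many sets containing its starting point, $q_\gamma-\ell(\gamma)$ grows at least exponentially until $q_\gamma$ reaches $\varepsilon$. Hence the trajectory has finite lifetime and a limit in $X$, which cannot lie in $Z$. So $m$ increases strictly to $\varepsilon$ along it.

Fix $s<s'<\varepsilon$. Flowing until $m\ge s'$ deforms $T\setminus(\Gamma\backslash Z)$ into $\Omega_s$, keeping points of $\Omega_s$ in $\Omega_s$. Points and paths can first be moved off $Z$ by general position. Thus $(T,\Omega_s)$ is $1$-connected, and the lemma follows. ∎

## 5. Topology at infinity

**Theorem 5.1.** Assume $(*)$. Then $\operatorname{cd}\Gamma\le n-r$. If $r\ge3$, the following also holds.

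(E) For every compact $C\subset M$ there is a compact $D\supset C$ such that $X\setminus\widetilde D$ lies in one component of $X\setminus\widetilde C$, and every loop in $X\setminus\widetilde D$ contracts in $X\setminus\widetilde C$.

*Proof.* The manifold $M$ is oriented because $G$ is connected.

*The dimension bound.* Choose a closed subpolyhedron $Q$ with $M_{\ge\varepsilon}\subset Q\subset M_{\ge\varepsilon/2}$. Let $j>n-r$. By Proposition 4.2, a class in $H^j(M;\mathcal L)$ vanishes on $T$, and hence on $M\setminus Q$. Its Poincaré dual therefore comes from $H^{lf}_{n-j}(Q;\mathcal L)$. It is zero by Proposition 2.3(a). So $\operatorname{cd}\Gamma\le n-r$.

*Components.* For a covering $p$, the sections of the local system $p_*\mathbb R$ over an open set are the locally constant functions on its preimage. Take $p:X\to M$, and a locally constant function on $X\setminus\widetilde C$ with different values on different components. We have
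$$H^1_c(M;p_*\mathbb R)\cong H_{n-1}(M;p_*\mathbb R)=0.$$
So for some compact $D$, the corresponding section over $M\setminus D$ extends over $M$. The function is therefore constant on $X\setminus\widetilde D$. This proves the first part of (E).

*Loops.* Let $r\geq 3$, and shrink $\varepsilon$ so that $T\cap C=\emptyset$. Consider pairs $(\Omega,E)=(\Omega_s,T\setminus D)$, directed by increasing $s$ and increasing compact $D\subset M$.

The complements $T\setminus(\Omega\cup E)=D\cap\{m\le s\}$ are cofinal among compact subsets of $T$. By Poincaré duality and Proposition 4.2,
$$\varinjlim H^k(T,\Omega\cup E;\mathcal L)=H^k_c(T;\mathcal L)=0\qquad(k\le2).$$
Lemma 4.3, the exact sequence of the triple $(T,\Omega\cup E,\Omega)$, and excision give
$$\varinjlim H^k(E,\Omega\cap E;\mathcal L)=0\qquad(k=0,1). \tag{3}$$

Start with $s=\varepsilon/2$ and with the set $D$ supplied by Proposition 2.3(b) for $C$ and $\varepsilon/2$. Let $p$ be the disjoint union of the universal covers of the components of $T$. Take a locally constant function separating the components of $p^{-1}(\Omega\cap E)$.

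By (3) with $k=1$, there is a later pair $(\Omega',E')$, with parameters $(s',D')$, such that the restriction of this section to $\Omega'\cap E'$ extends over $E'$. A lift of a path in $E'$ with endpoints in $\Omega'$ therefore has both endpoints in one component of $p^{-1}(\Omega\cap E)$. Consequently:

(i) Every path in $E'$ with endpoints in $\Omega'$ is homotopic in $T$, relative to its endpoints, into $\Omega\cap E$.

Next apply (3) with $k=0$ to the indicator function of the components of $E'$ that miss $\Omega'$. We obtain a compact $D''\supset D'$ such that:

(ii) Every point of $T\setminus D''$ can be joined within $E'$ to $\Omega'$.

Consider a loop in $M\setminus D''$ that contracts in $M$. By (ii), after a homotopy in $M\setminus D'$ it passes through $\{m>s'\}$. It is then a finite concatenation of paths in $\{m>s'\}\setminus D'$ and paths in $E'$ with endpoints in $\Omega'$.

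By (i), the loop is homotopic in $M\setminus C$ to a loop in $M_{\ge\varepsilon/2}\setminus D$. That loop contracts in $M\setminus C$ by Proposition 2.3(b). Lifting to $X$ completes the proof. ∎

## 6. Large subgroups that are not Zariski dense

It remains to understand when $(*)$ fails.

A *horospherical subalgebra* is the nilradical of a proper parabolic subalgebra. Fix an Iwasawa subalgebra $\mathfrak a\oplus\mathfrak n$ with simple roots $\Pi$. For nonempty $J\subset\Pi$, let $\mathfrak u_J$ be the ideal of $\mathfrak n$ generated by the root spaces $\mathfrak g_\beta$, $\beta\in J$. We use the following standard facts; see [BM, §2.2].

- Summing the coefficients of the roots in $J$ defines a grading $\mathfrak g=\bigoplus_{|i|\le s}\mathfrak g_i$ with $\mathfrak u_J=\mathfrak g_{>0}$. Here $s$ is the degree of the highest root. It equals the nilpotency class of $\mathfrak u_J$ and increases strictly with $J$.
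- For any nontrivial grading of $\mathfrak g$, the centralizer of the positive part is the top graded piece. Indeed, a nonzero centralizing vector of degree $i$ generates an ideal contained in $\mathfrak g_{\le i}$.
- The horospherical subalgebras contained in $\mathfrak n$ are exactly the $\mathfrak u_J$, since their Killing orthogonals are the parabolic subalgebras containing $\mathfrak n^\perp$. In particular, sums of them are horospherical. The same holds over $\mathbb C$.

**Lemma 6.1.** Let $\Delta<G$ be neat, discrete and not Zariski dense, with $d(\Delta)>n-r$. Let $H$ be its Zariski closure, and let $U'$ be the Zariski closure of the intersection of $\Delta$ with the unipotent radical of $H$.

(a) The algebra $\mathfrak u'$ contains a horospherical subalgebra. Hence it contains a largest one, $\mathfrak u$, which is normalized by $H$.

(b) Suppose that $\mathfrak u$ is abelian and $\mathfrak u\ne\mathfrak u'$. Then we can identify $\mathfrak g$ with $\mathfrak{sl}(E\oplus W)$ over $\mathbb D=\mathbb R,\mathbb C$ or $\mathbb H$, with $\dim_{\mathbb D}E\ge2$, so that
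$$\mathfrak u=\operatorname{Hom}(W,E),\qquad\mathfrak{sl}(E)\subset\mathfrak h,\qquad\mathfrak u'\subset\mathfrak{sl}(W)\oplus\mathfrak u.$$

*Proof.* Let $R$ be the radical of $H$, and let $R_1$ be the Zariski closure of $\Delta\cap R$. The commutators $[\Delta,\Delta\cap R]$ lie in $\Delta$ and in the unipotent radical of $H$. So $[H,R_1]\subset U'$.

Let $H_1$ be the product of $R_1$ with a maximal semisimple subgroup of $H$. Then $\delta(H_1)\ge d(\Delta)>n-r$. Write $\mathfrak h_1=\mathfrak m\oplus\mathfrak u_1$, the sum of a reductive part and the unipotent radical. We have
$$[\mathfrak h,\mathfrak u_1]\subset\mathfrak u'\subset\mathfrak u_1.$$

By Borel–Tits [BT] and the conjugacy of Levi subgroups, there is a parabolic subalgebra $\mathfrak q=\mathfrak l\oplus\mathfrak u_Q$, possibly $\mathfrak g$, with $\mathfrak m\subset\mathfrak l$ and $\mathfrak u_1\subset\mathfrak u_Q$. Choose Iwasawa subalgebras of $\mathfrak m$ and $\mathfrak l$ with $\mathfrak a_M\subset\mathfrak a$ and $\mathfrak n_M\subset\mathfrak n_L$. Put $\mathfrak n=\mathfrak n_L\oplus\mathfrak u_Q$ and $\mathfrak n_1=\mathfrak n_M\oplus\mathfrak u_1$.

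Since $\dim\mathfrak n=n-r$, the bound on $\delta(H_1)$ reads
$$\dim\mathfrak a_M>\dim(\mathfrak n/\mathfrak n_1).$$
So some nonzero $v\in\mathfrak a_M$ acts trivially on $\mathfrak n/\mathfrak n_1$. Then $[v,\mathfrak u_Q]\subset\mathfrak u_1$. Also $[v,\mathfrak l]=[v,\mathfrak m]$, because
$$\dim[v,\mathfrak l]=2\dim[v,\mathfrak n_L]=2\dim[v,\mathfrak n_M]=\dim[v,\mathfrak m].$$

Thus $v$ belongs to the ideal $\mathfrak j=\{x\in\mathfrak m:[x,\mathfrak q]\subset\mathfrak h_1\}$ of $\mathfrak m$. This ideal centralizes an $\mathfrak m$-invariant complement of $\mathfrak m$ in $\mathfrak l$, so it is an ideal of $\mathfrak l$. Since $\mathfrak g$ is simple and $\mathfrak h\ne\mathfrak g$, it follows that $\mathfrak q\ne\mathfrak g$.

Complete reducibility gives $\mathfrak u_Q=\mathfrak u_Q^{\mathfrak j}\oplus[\mathfrak j,\mathfrak u_Q]$. Hence the subalgebra generated by $[\mathfrak j,\mathfrak u_Q]$ is an ideal of $\mathfrak q$. It lies in $\mathfrak u'$, since
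$$[\mathfrak j,\mathfrak u_Q]=[\mathfrak j,[\mathfrak j,\mathfrak u_Q]]\subset[\mathfrak h,\mathfrak u_1].$$
Therefore $\mathfrak u_{\{\beta\}}\subset\mathfrak u'$ for every simple root $\beta$ that is not a root of $\mathfrak l$ and does not vanish on $\mathfrak j\cap\mathfrak a$. Such roots exist in each of the two possible cases:

1. The ideal $\mathfrak j$ contains a noncompact simple factor of $\mathfrak l$, with simple roots $\Pi_1$. Then every root of $\Pi\setminus\Pi_1$ adjacent to $\Pi_1$ qualifies.
2. It contains no such factor. Then $v$ is central in $\mathfrak l$, and every simple root with $\beta(v)\ne0$ qualifies.

This proves (a).

For (b), we have $\mathfrak u=\mathfrak u_{\{\beta\}}$, where $\beta$ has coefficient $1$ in the highest root. In case 2, all other simple roots vanish on $v$, so $v$ has nonzero trace on $\mathfrak u'$. This is impossible, because $\Delta$, and hence $H$, preserves volume on $\mathfrak u'$.

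So case 1 holds, and $\Pi_1$ is a component of $\Pi\setminus\{\beta\}$. If it were the only component, we would have $\mathfrak u'\subset\mathfrak u_Q=\mathfrak u$. Thus $\beta$ disconnects the Dynkin diagram.

A disconnecting vertex with coefficient $1$ occurs only in type $A_r$, $r\ge3$. So $\mathfrak g=\mathfrak{sl}_{r+1}(\mathbb D)$. After dualizing if necessary, $\Pi_1$ corresponds to $\mathfrak{sl}(E)$. Then $\mathfrak u'\subset\mathfrak u_Q\subset\mathfrak{sl}(W)\oplus\mathfrak u$. ∎

**Proposition 6.2.** A neat, discrete, Zariski dense subgroup $\Gamma<G$ that is not a lattice satisfies $(*)$.

*Proof.* We use the theorem of Benoist–Miquel [BM], which extends work of Oh: *a Zariski dense discrete subgroup of $G$ containing a lattice of a nontrivial horospherical subgroup is a lattice in $G$.*

Suppose that $\Delta\le\Gamma$ violates $(*)$, and take $\mathfrak u\subset\mathfrak u'$ from Lemma 6.1. The lattice $\Delta\cap U'$ gives $\mathfrak u'$ a rational structure. To reach a contradiction, it suffices to find a rational horospherical subalgebra of $\mathfrak u'$.

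The group $\operatorname{Aut}(\mathbb C)$ acts on $\mathfrak u'_{\mathbb C}$ by semilinear Lie algebra automorphisms. A subspace is defined over $\mathbb Q$ exactly when it is invariant.

**Step 1: generic stabilizers.** Let $\mathfrak w\subset\mathfrak u'$ be a nonzero rational abelian subalgebra. Let $w\in\bigwedge^{\dim\mathfrak w}\mathfrak g$ be a volume element of $\mathfrak w$, and put
$$\mathfrak s_g=\{x\in\mathfrak u':x\cdot gw=0\}.$$
We show that we may assume:

(F) For every such $\mathfrak w$, we have $\mathfrak s_g=0$ for Zariski generic $g$.

Let $\mathcal D$ be the set of logarithms of unipotent elements of $\Gamma$. It has finite intersection with bounded sets. For $\gamma\in\Gamma$, the lattice $\gamma(\mathfrak w\cap\mathcal D)$ lies in $\mathcal D$ and has covolume proportional to $\|\gamma w\|$. If this norm is bounded, Minkowski's theorem gives the lattice a bounded basis. So $\Gamma w$ has finite intersection with bounded sets.

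Let $S$ be the stabilizer of $\gamma w$ in $U'$. It follows that $(\Delta\cap U')S$ is closed in $U'$. Since $(\Delta\cap U')\backslash U'$ is compact, $\Delta\cap S$ is cocompact in $S$. Thus $\mathfrak s_\gamma$ is rational for every $\gamma\in\Gamma$.

Suppose that the generic dimension of $\mathfrak s_g$ is positive. The rational map $g\mapsto\mathfrak s_g$ to a Grassmannian is not constant. Otherwise the annihilator of the span of $Gw$ would be a nonzero ideal, and $\mathfrak w$ would be an ideal of $\mathfrak g$.

Let $\mathcal K$ be the field of real rational functions on $\mathbf G$ that take rational values at all points of $\Gamma$ in some nonempty Zariski open set. It is invariant under translation by $\Gamma$. A ratio of Plücker coordinates of $\mathfrak s_g$ gives a nonconstant member of $\mathcal K$. Let $\mathfrak g$ act by left invariant derivations, and put
$$\mathfrak g_{\mathbb Q}=\{x\in\mathfrak g:x\mathcal K\subset\mathcal K\}.$$

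This is a $\Gamma$-invariant Lie algebra over $\mathbb Q$, and it contains $\mathcal D$. Indeed, let $x\in\mathcal D$, let $\psi\in\mathcal K$, and let $\gamma\in\Gamma$ be generic. The rational function $t\mapsto\psi(\gamma e^{tx})$ takes rational values at all but finitely many integers. It therefore lies in $\mathbb Q(t)$, and its derivative at $0$ is rational. By simplicity, $\mathfrak g_{\mathbb Q}$ spans $\mathfrak g$.

The annihilator of $\mathcal K$ in $\mathfrak g$ is a proper $\Gamma$-invariant subspace, so it is zero. Suppose that $\sum c_ix_i=0$, with $x_i\in\mathfrak g_{\mathbb Q}$ and $c_i\in\mathbb R$. For any $\mathbb Q$-linear map $\lambda:\mathbb R\to\mathbb Q$, evaluation at generic points of $\Gamma$ shows that $\sum\lambda(c_i)x_i$ annihilates $\mathcal K$. So this element is zero. Real dependence therefore implies rational dependence.

Hence $\mathfrak g_{\mathbb Q}$ is a rational form of $\mathfrak g$ extending that of $\mathfrak u'$. All Galois conjugates of $\mathfrak u_{\mathbb C}$ are now horospherical and lie in $\mathfrak u'_{\mathbb C}$. Their sum is horospherical and rational, as required.

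We may thus assume (F). It then also holds for generic complex $g$, after complexification.

**Step 2: $\mathfrak u$ is not abelian.** We show that $\mathfrak u$ itself is rational. Use the grading with $\mathfrak u=\mathfrak g_{>0}$ and top degree $s\ge2$. Let $P=LU$ be the corresponding parabolic subgroup.

Choose a nonzero rational $z$ in the centre of $\mathfrak u'$. Then $z\in\mathfrak g_s$. The graded Jacobson–Morozov lemma gives an $\mathfrak{sl}_2$-triple $(z,h,f)$ with $h\in\mathfrak g_0$ and $f\in\mathfrak g_{-s}$.

We have $[\mathfrak g,f]=[\mathfrak g_{\ge0},f]$. So, over $\mathbb C$, the orbit $Pf$ is open in $\mathbf Gf=\mathbf Gz$. By (F), the set of $y\in\mathbf Gz$ for which $\operatorname{ad}y$ is injective on $\mathfrak u'$ is nonempty and open. It is $U$-invariant, so it meets $Lf$. Consequently $\operatorname{ad}f$ is injective on $\mathfrak u$, and
$$\operatorname{ad}y\ \text{ is injective on }\mathfrak u'\text{ for generic }y\in\mathfrak g_{-s}. \tag{4}$$

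Since $(\operatorname{ad}z)^3=0$, the eigenvalues of $h$ are integers in $[-2,2]$. The space $\mathfrak u$ is $h$-invariant and killed by $z$, so its weights are nonnegative. Weight zero does not occur, because $f$ is injective on $\mathfrak u$.

Thus $\mathfrak u$ lies in the positive part of the $h$-grading, which is horospherical of class at most two. As $\mathfrak u$ has class at least two, they coincide. So $s=2$, and $Z:=\mathfrak g_2$ is the $2$-eigenspace of $h$. In particular, $(\operatorname{ad}z)^2:\mathfrak g_{-2}\to Z$ is bijective.

Write $\mathfrak u'=\mathfrak v\oplus\mathfrak u$ with $\mathfrak v\subset\mathfrak g_0$, and let $B$ be the Killing form. Since $\mathfrak v$ centralizes $z$, it preserves the nondegenerate symmetric form
$$(y,y')=B((\operatorname{ad}z)^2y,y')\qquad\text{on }\mathfrak g_{-2}.$$

Now complexify, and let $\sigma\in\operatorname{Aut}(\mathbb C)$. The space $Z^\sigma$ is the centralizer of $\mathfrak u^\sigma$ in $\mathfrak u'$. Put
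$$a=\dim\mathfrak u/(\mathfrak u\cap\mathfrak u^\sigma),\qquad b=\dim Z/(Z\cap Z^\sigma).$$
Suppose that $a>0$, and let $y\in\mathfrak g_{-2}$ be generic.

The projection $\mathfrak v_1$ of $\mathfrak u^\sigma$ to $\mathfrak v$ has dimension $a$. Its fixed space in $Z$ is $Z\cap Z^\sigma$. By duality, $[\mathfrak v_1,\mathfrak g_{-2}]$ has dimension $b$. Invariance of the symmetric form gives
$$[\mathfrak v_1,y]\subset[\mathfrak v_1,\mathfrak g_{-2}]\cap y^\perp.$$
By (4) the left side has dimension $a$. So $b>0$, and genericity of $y$ gives $a\le b-1$.

On the other hand, consider the pairing $B([y,x],x')$ for $x\in Z^\sigma$ and $x'\in\mathfrak u$. It vanishes for $x'\in\mathfrak u\cap\mathfrak u^\sigma$, so its rank is at most $a$. An element $x=x_0+x_1+x_2$ lies in its left kernel exactly when $[y,x_0]=[y,x_1]=0$. By (4), this means $x\in Z$. The rank is therefore $b$, so $b\le a$.

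This is a contradiction. Hence $a=0$ for all $\sigma$, and $\mathfrak u$ is rational.

**Step 3: $\mathfrak u$ is abelian.** Let $\widehat{\mathfrak u}$ be the smallest rational subspace containing $\mathfrak u$. Its complexification is the sum of the conjugates of $\mathfrak u_{\mathbb C}$, so it is an $H$-invariant ideal of $\mathfrak u'$. We show that it is horospherical.

We may assume $\widehat{\mathfrak u}\ne\mathfrak u$. By Lemma 6.1(b),
$$\widehat{\mathfrak u}=\mathfrak v\oplus\operatorname{Hom}(W,E),\qquad 0\ne\mathfrak v\subset\mathfrak{sl}(W).$$
Put $W_0=\mathfrak vW$ and $F=W/W_0$. Both are nonzero. The centre of $\widehat{\mathfrak u}$ is $\mathfrak z=\operatorname{Hom}(F,E)$. It is rational, and is normalized by the stabilizer of the flag $E\subset E\oplus W_0$.

Suppose that $\dim F>\dim E$. For every $g\in G$, the subspace $E+g(E\oplus W_0)$ is proper, so some nonzero $x\in\mathfrak u$ vanishes on it. This nilpotent element normalizes $g\mathfrak z$, and hence kills its volume element. That contradicts (F). So $\dim F\le\dim E$.

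Complexify. Then $\mathfrak u$ is a single matrix block $\operatorname{Hom}(W',E')$ if $\mathbb D=\mathbb R$ or $\mathbb H$. It is the sum of two such blocks if $\mathbb D=\mathbb C$. Put $k=\dim_{\mathbb C}E'\ge2$.

Let $\mathcal A$ be the set of all Galois conjugates of blocks. Its members are $H$-invariant abelian ideals spanning $\widehat{\mathfrak u}$. Each $\mathfrak b\in\mathcal A$ satisfies
$$\dim(\mathfrak b\cap\mathfrak z)\le k^2,\quad\text{with equality only if }\dim F=\dim E. \tag{5}$$

The image of $H$ in $\mathrm{GL}(\widehat{\mathfrak u})$ is defined over $\mathbb Q$, being the closure of the image of $\Delta$. So Galois conjugation permutes the simple factors of its semisimple quotient. Up to a character, each irreducible module is a tensor product of modules for these factors.

For a block $\mathfrak b$, the factor $\mathfrak{sl}(E')\cong\mathfrak{sl}_k$ acts nontrivially on every composition factor of $\mathfrak b$, and trivially on those of $\widehat{\mathfrak u}/\mathfrak b$. This property determines $\mathfrak b$. By conjugation, every member of $\mathcal A$ has such a factor, and distinct members have distinct factors. Thus a nonzero submodule contained in $j$ distinct members has dimension at least $k^j$.

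Call distinct members *partners* if they intersect nontrivially. Members that are not partners commute. The intersection of partners $\mathfrak b,\mathfrak b'$ is a nonzero ideal of a nilpotent algebra, so it meets $\mathfrak z$. By (5),
$$\mathfrak b\cap\mathfrak z=\mathfrak b'\cap\mathfrak z\quad\text{has dimension }k^2.$$
Since $k^3>k^2$, each member has at most one partner. Each block has a partner, since it is not central. In particular $\dim F=\dim E$.

Let $\mathfrak b$ be a block with partner $\mathfrak b'$. The space $\mathfrak b'\cap\mathfrak u$ commutes with $\mathfrak b$ and with every other member of $\mathcal A$. So it is central and equals $\mathfrak b\cap\mathfrak z$. This has two consequences.

First, $[\widehat{\mathfrak u},\mathfrak b]=[\mathfrak b',\mathfrak b]\subset\mathfrak z$ for each block. Hence $\mathfrak vW_0=0$, that is, $\mathfrak v\subset\operatorname{Hom}(F,W_0)$.

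Second, $\mathfrak b'$ projects onto a subspace of $\mathfrak v$ of dimension $\dim\mathfrak b-k^2$. This subspace centralizes the other block, if there is one. Since $\mathfrak v$ acts faithfully on $\mathfrak u$, the subspaces obtained from different blocks are independent. Therefore, in real dimensions,
$$\dim\mathfrak v\ge\dim\mathfrak u-\dim\mathfrak z=\dim\operatorname{Hom}(W_0,E)=\dim\operatorname{Hom}(F,W_0).$$

So $\mathfrak v=\operatorname{Hom}(F,W_0)$. Thus $\widehat{\mathfrak u}$ is the nilradical of the stabilizer of $E\subset E\oplus W_0$. It is rational and horospherical, as required. ∎

## 7. Proofs of the main theorems

**Proof of Theorem B.** Suppose first that $\Gamma$ is finitely generated, and let $\Gamma_0$ be a neat subgroup of finite index. If $\Gamma$ is Zariski dense, $\Gamma_0$ satisfies $(*)$ by Proposition 6.2. If $\Gamma$ has no nontrivial unipotents, it does so by Lemma 6.1(a). Theorem 5.1 and Serre's theorem on finite index subgroups of torsion-free groups give
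$$\operatorname{cd}\Gamma=\operatorname{cd}\Gamma_0\le n-r.$$

In general, $\Gamma$ is a directed union of finitely generated subgroups satisfying the same hypotheses. In the Zariski dense case this holds because the identity components of their closures stabilize at a nontrivial normal subgroup of $\mathbf G$. Homology commutes with directed unions, so $\operatorname{hd}\Gamma\le n-r$. ∎

For Theorem A we use two results from manifold topology.

**Siebenmann [S].** Consider an isolated end of a smooth manifold of dimension at least six. Suppose that its fundamental group system is stable, with finitely presented limit $\pi$. Then the end has arbitrarily small connected closed manifold neighbourhoods $V$, with compact boundary, for which $\pi\to\pi_1V$ is an isomorphism. If these have the homotopy type of finite complexes, the end has a smooth collar.

**Guilbault [Gu].** If $N$ is an open manifold of dimension at least five with the homotopy type of a finite complex, then $N\times\mathbb R$ is homeomorphic to the interior of a compact manifold with boundary.

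**Proof of Theorem A.** A tame aspherical manifold has fundamental group of type F. For the converse, let $\Gamma$ be of type F. The lattice case is known [BS], so assume that $\Gamma$ is not a lattice. Let $\Gamma_0$ be a neat normal subgroup of finite index. Since $r\ge3$, we have $n\ge9$.

*Case 1: $\Gamma_0$ satisfies $(*)$.* By Proposition 6.2, this includes all Zariski dense $\Gamma$. Theorem 5.1 gives property (E) for $\Gamma_0$. It also holds for $\Gamma$, because the two families of sets $\widetilde C\subset X$ are mutually cofinal.

So $M$ has one end. Choose cofinal connected neighbourhoods $N_1\supset N_2\supset\cdots$ of infinity such that each inclusion $\widetilde N_{i+1}\to\widetilde N_i$ is trivial on $\pi_0$ and $\pi_1$. Then each map $\pi_1N_i\to\Gamma$ is onto, and the image of $\pi_1N_{i+1}$ in $\pi_1N_i$ maps isomorphically to $\Gamma$. Thus the fundamental group at infinity is stable and maps isomorphically to $\Gamma$.

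Let $V$ be one of Siebenmann's neighbourhoods, and triangulate $(M,V)$. Then $\widetilde V$ is the universal cover of $V$. There is an exact sequence of free $\mathbb Z\Gamma$-complexes
$$0\to C_*(\widetilde V)\to C_*(X)\to C_*(X,\widetilde V)\to0.$$
The last complex is finitely generated, since $M\setminus V$ is relatively compact. The middle one is chain equivalent to a finite free complex, since $\Gamma$ is of type F. Hence the first is too.

By Wall's finiteness theorem [W], $V$ has the homotopy type of a finite complex. Siebenmann's theorem shows that $M$ is tame, with connected boundary and $\pi_1\partial\overline M\cong\Gamma$. Finally,
$$H_k(\overline M,\partial\overline M;\mathbb Z\Gamma)\cong H^{n-k}(\Gamma;\mathbb Z\Gamma)=0\qquad(k<r).$$
The relative Hurewicz theorem shows that the pair is $(r-1)$-connected.

*Case 2: $\Gamma_0$ does not satisfy $(*)$.* Then it is not Zariski dense, by Proposition 6.2, and $d(\Gamma_0)>n-r$, by Lemma 3.1. Apply Lemma 6.1 to $\Delta=\Gamma_0$.

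The group $\Gamma$ normalizes $U'$ and its lattice $\Gamma_0\cap U'$. So it preserves, up to sign, a volume element $w$ of $\mathfrak u'$. It also normalizes $\mathfrak u$, and therefore lies in the corresponding parabolic subgroup $P=LU$.

The group $P$ is transitive on $X$, and we may take $K\cap P\subset L$. Let $a_t$ be the central one-parameter subgroup of $L$ that defines the grading. The formulas
$$\phi_t(po)=pa_to,\qquad h(po)=\log\|p^{-1}w\|\qquad(p\in P)$$
define a smooth flow and a smooth function, both of which descend to $M$.

Each algebra $p^{-1}\mathfrak u'$ lies between $\mathfrak g_{>0}$ and $\mathfrak g_{\ge0}$. So $a_t$ multiplies its volume element by $e^{ct}$, with $c>0$ independent of $p$. Thus $h\circ\phi_t=h-ct$, and
$$M\cong h^{-1}(0)\times\mathbb R.$$

If $h^{-1}(0)$ is compact, we are done. Otherwise it is an open manifold of finite homotopy type, and Guilbault's theorem gives a topological compactification of $M$. Its collared ends satisfy Siebenmann's homotopy conditions, so $M$ is also smoothly tame. ∎
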